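\documentclass[aps,prl,twocolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\per}{\mathrm{per}\,}
\begin{document}
\title{The Bose Glass at Finite Hopping Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bose glass of disordered hard-core lattice bosons is proved to
exist in every dimension, at nonzero density. The one-body density
matrix decays exponentially, the stiffness vanishes, there is no gap,
and the density is strictly monotone in the chemical potential. The
glass borders the Mott insulator for any strength of disorder, and
extends over all fillings for strong disorder. When the hopping range
contains $K$ sites, the localized line of mean-field theory opens into
a region reaching a distance $(a-o(1))/\ln K$ into the band, where $a$
is the constant in the essential singularity of the mean-field order
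parameter. The susceptibility is calculated for $K\to\infty$ and
diverges exactly at this boundary. Exponential decay is also proved for
the disordered Bose--Hubbard model at small hopping.
\end{abstract}
\maketitle

Whether disorder can localize interacting particles at nonzero density
has been asked since Anderson treated a single particle
\cite{anderson}. For bosons the expected answer is the Bose glass
\cite{fisher}, a ground state with neither a gap nor superfluid order.
P\'azm\'andi, Zim\'anyi and Scalettar (PZS) \cite{pzs} found a trace of
it for hard-core bosons with infinite-range hopping. For a triangular
distribution of site energies of half width $\Delta>\Delta_c=2\ln2$,
the first hole added to the Mott insulator is localized. This phase is
only the line $\mu=\Delta$, on which the density of holes is zero. At
$\mu=\Delta-\delta$ the system is already superfluid, with an order
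parameter of size $\sqrt\delta\,e^{-a/\delta}$, where
\begin{equation}
a=\Delta(\Delta-\Delta_c)/2 .
\end{equation}
PZS conjectured that the line opens into a region when the range of
hopping is finite. Below we prove this conjecture in every dimension
and calculate how far the region extends.

Infinite-range models have since been treated rigorously
\cite{complete}. At finite range, rare-region arguments exclude a
direct Mott--superfluid transition \cite{fisher,pollet}, and the cavity
method gives a threshold logarithmic in the connectivity of a Bethe
lattice \cite{fim}, but neither yields a proof of localization. Proofs
are known in one dimension, where the bosons map to free fermions
\cite{oned}, for a fixed number of particles \cite{few}, and for quantum
Ising and rotator models, which can be compared with classical
ferromagnets \cite{ckp}. We know of none for bosons at nonzero density
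in $d\ge2$. Our starting point is the Simon--Lieb inequality
\cite{simonlieb} for the quantum XY model, due to Heeney, Lis, Ryan and
Ueltschi \cite{hlru}, who applied it to nonrandom models at positive
temperature. We use it in place of the resolvent identity in the
multiscale method of Refs.~\cite{msa}. The main new ingredient is a
bound on many-body resonances that is uniform in the hopping range.

A heuristic argument shows what to expect. In mean-field theory the
insulator is stable when the average of $1/|v|$ is less than one, $v$
being the energy needed to put a hole on a site. Once $\mu$ enters the
band this average diverges logarithmically, with coefficient
$2\delta/\Delta^2$. A site with $K$ neighbors, however, rarely has one
with $|v|\ll1/K$. If the logarithm is cut off there, stability requires
$\Delta_c/\Delta+(2\delta/\Delta^2)\ln K<1$, that is,
$\delta<a/\ln K$. The glass should thus end where the mean-field gap
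reaches the level spacing, as in Anderson's criterion for
superconducting grains \cite{grain}. The task is to show that the
discarded resonances, which occur at arbitrarily small energies, cannot
order the system.

For a finite set $\Lambda\subset\mathbb Z^d$, consider
\begin{equation}
H_\Lambda=\sum_{x\in\Lambda}v_xn_x-\sum_{x,y\in\Lambda}t_{xy}a_x^\dagger a_y,
\qquad v_x=\mu+h_x .
\label{ham}
\end{equation}
Here $a_x^\dagger$ creates a hard-core hole in the filled lattice and
$n_x=a_x^\dagger a_x$. Distances are in the maximum norm, and
$K=(2R+1)^d$ with $R\ge1$. The hopping is symmetric and translation
invariant. It obeys $0\le t_{xy}\le1/K$ for $0<|x-y|\le R$ and vanishes
otherwise, and we put $\hat t=\sum_yt_{xy}<1$. Any nonnegative hopping
of finite range has this form in suitable units. We call it \emph{flat}
if all allowed entries equal $1/K$; on a torus of side $2R+1$ this is
the model of PZS. The $h_x$ are independent. Their density $P$ is even,
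positive on $(-\Delta,\Delta)$, zero outside, and of finite total
variation $V$, so that $P\le V/2$. The triangular density is
$(\Delta-|h|)/\Delta^2$. Disorder averages are written $\E$, and
ground-state expectations $\langle\cdots\rangle$.

In each connected component of $\Lambda$ and each number sector the
lowest state is unique, by the Perron--Frobenius theorem. A uniform
shift of $v$ by $s$ moves the lowest $N$-hole energy $E_N$ by $sN$.
Hence the ground state is unique with probability one. Let $N$ be its
hole number and $g=\min_{N'\ne N}(E_{N'}-E_N)/|N'-N|$ its charge gap.
Define
\begin{gather}
G^\Lambda_{xy}(\tau)=\langle T_\tau a_x(\tau)a_y^\dagger(0)\rangle,\nonumber\\
\bar G^\Lambda_{xy}=\sup_\tau G^\Lambda_{xy}(\tau),\qquad
\chi^\Lambda_{xy}=\int_{-\infty}^\infty G^\Lambda_{xy}(\tau)\,d\tau .
\end{gather}
These are nonnegative and symmetric in $x,y$. Also
$\langle a_y^\dagger a_x\rangle\le\bar G_{xy}\le1$, and
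$\chi_{xy}\le1/g$ by the Schwarz inequality. We call the system
\emph{localized} if there are $C,c>0$ such that, for all $\Lambda,x,y$
and with $\rho=|x-y|/R$,
\begin{equation}
\Prob\{\bar G^\Lambda_{xy}>Ce^{-c\rho}\}\le C\exp(-c\rho^{1/12}).
\label{loc}
\end{equation}
This excludes off-diagonal long-range order. The proof will also give
almost sure exponential decay in infinite volume, and zero stiffness.

For $\mu\ge\Delta+\hat t$ there are no holes, and the system is a Mott
insulator. We approach the boundary of the glass first from this side
and then from higher densities, and establish four statements.

(A) \emph{Take flat hopping and triangular $P$. If $\Delta>\Delta_c$
and $0<b<a$, then for large $K$ the system is localized for all
$\mu\ge\Delta-b/\ln K$. If $\Delta\le\Delta_c$, the same holds for
$\mu\ge\lambda_0+\epsilon$, where $\epsilon>0$ is arbitrary and
$\lambda_0\ge\Delta$ solves $\E(\lambda_0+h)^{-1}=1$. The constants in
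Eq.~(\ref{loc}) do not depend on $K$ or $\mu$.}

(B) \emph{For any $P$, and any hopping that is nonzero on
nearest-neighbor bonds, there is $\delta_0>0$ such that the system is
localized for $\Delta+\hat t-\delta_0\le\mu\le\Delta+\hat t$. For fixed
$K$ and small enough $V$ it is localized at every $\mu$. For triangular
$P$ and large $K$, $\Delta\ge(2+\epsilon)\ln K$ suffices for this.}

(C) \emph{At all these points with $|\mu|<\Delta+\hat t$, the density
is strictly monotone in $\mu$, and $g\to0$ almost surely along growing
cubes.}

(D) \emph{Take flat hopping, triangular $P$, $\Delta>\Delta_c$ and
$\mu=\Delta-b/\ln K$ with $b>0$. Let
$S_x=\sum_{z,y}t_{xz}\chi^\Lambda_{zy}$, the response of the molecular
field at $x$ to a uniform in-plane field. Let $K\to\infty$, with
$\Lambda$ containing a cube about $x$ whose side, divided by $R$, tends
to infinity. Then, in probability,}
\begin{equation}
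1+S_x\longrightarrow
\begin{cases}\Delta^2/[2(a-b)],& b<a,\\ \infty,& b\ge a.\end{cases}
\label{sus}
\end{equation}
\emph{The mean density of holes is $b^2/(2\Delta^2\ln^2K)+O(K^{-c})$.}

The basic inequality states that, for $x\in A\subset\Lambda$,
\begin{align}
G^\Lambda_{xy}(\tau)\le{}&G^A_{xy}(\tau)\nonumber\\
&+\sum_{u\in A,\,z\notin A}t_{uz}\int G^A_{xu}(\tau-s)G^\Lambda_{zy}(s)\,ds,
\label{sl}
\end{align}
with $G^A_{xy}=0$ if $y\notin A$. This is the number-conserving,
zero-temperature form of Theorem 2.4(b) of Ref.~\cite{hlru}. We include
the switching proof, which follows their idea, because a four-point
version is needed too. It holds for any symmetric $t\ge0$ and any real
$v$. (Perfect matchings were used for this model earlier in
Ref.~\cite{bg}.)

Divide the imaginary time circle into $n$ slices of width
$\sigma=\beta/n$. Let $\mathcal A$ be the matrix on
$\Lambda\times\mathbb Z_n$ with unit diagonal whose only other entries
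are $e^{-\sigma v_x}\delta_{xy}+\sigma t_{xy}$, in row $(x,k+1)$ and
column $(y,k)$. For subsets $X',X$ of $\Lambda$, let $\mathcal T(X',X)$
be the permanent of the corresponding submatrix of
$e^{-\sigma v}+\sigma t$, or zero if their sizes differ. Then
$\mathcal T=1-\sigma H+O(\sigma^2)$. Sorting permutations by the sites
they move in each slice gives $\per\mathcal A={\rm Tr}\,\mathcal T^n$.
Deleting column $(x,k)$ inserts $a_x$ at slice $k$, and deleting the
row inserts $a_x^\dagger$. Write $\Gamma(\xi;\eta)$ for the permanent
with column $\xi$ and row $\eta$ deleted, divided by $\per\mathcal A$.
Define $\Gamma(\xi\xi';\eta\eta')$ likewise, and let $\Gamma_A$ refer
to the submatrix on $\mathcal U=A\times\mathbb Z_n$.

A permanent is a weighted sum over matchings of columns to rows. Take a
matching $\pi$ that misses only $\xi\in\mathcal U$ and $\eta$, and a
perfect matching $\pi'$ of $\mathcal U$. From $\xi$ follow edges of
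$\pi'$ and $\pi$ alternately. The path cannot repeat a vertex. Stop
when it reaches $\eta$, or a row $\eta'$ that $\pi$ joins to a column
$\xi'\notin\mathcal U$. Exchange the edges of $\pi$ and $\pi'$ along
the path, and in the second case remove the edge $\eta'\xi'$. The path
can be read off from the new pair, so this map is injective. It
preserves weights apart from the removed edge. Hence
\[
\Gamma(\xi;\eta)\le\Gamma_A(\xi;\eta)+
\sum_{\eta'\in\mathcal U,\,\xi'\notin\mathcal U}
\Gamma_A(\xi;\eta')\mathcal A_{\eta'\xi'}\Gamma(\xi';\eta).
\]
Letting $n\to\infty$ gives Eq.~(\ref{sl}) at temperature $1/\beta$.
The ground state is unique and has $\langle a_x\rangle=0$, so in a
given sample the thermal $G$ decays exponentially on $|\tau|\le\beta/2$,
uniformly in $\beta$. Dominated convergence then allows
$\beta\to\infty$.

Next consider the three numbers $\Gamma(\xi\xi';\eta\eta')$,
$\Gamma(\xi;\eta)\Gamma(\xi';\eta')$ and
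$\Gamma(\xi;\eta')\Gamma(\xi';\eta)$. Multiplied by
$(\per\mathcal A)^2$, each counts pairs of matchings in which each of
the four vertices is missed by exactly one matching. The alternating
path from $\xi$ ends at one of the other three vertices. Exchanging
along it gives, injectively, a pair counted by one of the other two
numbers. Each number is therefore at most the sum of the other two:
\begin{equation}
|\Gamma(\xi\xi';\eta\eta')-\Gamma(\xi;\eta)\Gamma(\xi';\eta')|
\le\Gamma(\xi;\eta')\Gamma(\xi';\eta).
\label{wick}
\end{equation}
This passes to the time-ordered ground-state correlations.

Two consequences of Eq.~(\ref{sl}) will be used throughout. Let $\nu_x$
be $\langle n_x\rangle$ if $v_x>0$ and $\langle1-n_x\rangle$ if
$v_x<0$, and put $T_x=(t\bar G)_{xx}$. The choice $A=\{x\}$ gives
\begin{gather}
|v_x|\chi_{xy}\le\delta_{xy}+(t\chi)_{xy},\qquad |v_x|\nu_x\le T_x,\nonumber\\
|v_x|\bar G_{xy}\le(t\bar G)_{xy}\quad(x\ne y).
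\label{one}
\end{gather}
For the second, tile the lattice by blocks of side $R$, labeled by
$i\in\mathbb Z^d$. Hopping connects only equal or adjacent blocks. For
a function $F$ on sites, write $F(i)$ for its sum over block $i$. Let
$Q=Q_L(i)$ be the set of sites of $\Lambda$ in blocks within distance
$L$ of $i$, and $\partial Q$ those at distance exactly $L$. Set
\[
\phi_L(i)=\frac{3^d}{K}\sum_{x\in i,\,u\in\partial Q}\chi^Q_{xu},\qquad
\Phi_L(i)=\frac{3^d}{K}\sum_{x,u\in Q}\chi^Q_{xu}.
\]
Let $F_x$ be $\chi_{xy}$ or $\bar G_{xy}$, in any set containing $Q$,
or a sum of these over $y$, with $y\notin Q$. Then
\begin{equation}
F(i)\le\phi_L(i)F^*,\qquad F(j)\le\Phi_L(i)F^*\quad(|j-i|\le L),
\label{block}
\end{equation}
where $F^*=\max_{|j'-i|=L+1}F(j')$.

The first step is to bound the probability of a small gap. Wegner's
argument \cite{wegner} needs monotonicity in each $v_x$, which we do
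not know for $E_{N+1}-E_N$. We use only uniform shifts. In a finite set
$Q$, let $N_0$ be the number of negative $v_x$. For an integer $J\ge1$,
let $f(v)$ be $N-N_0$ truncated to $[-J,J]$, and put
$Df=f(v-\epsilon)-f(v+\epsilon)$. If no $|v_x|$ is below $\epsilon$,
the shifts leave $N_0$ unchanged, and $Df\ge0$ because $N$ is monotone.
If in addition $g<\epsilon$ and $|N-N_0|<J$, then $Df\ge1$. In all
cases $Df\ge-2J$. The densities of $v-\epsilon$ and $v+\epsilon$ differ
by at most $2\epsilon V|Q|$ in $L^1$, so $\E Df\le2J\epsilon V|Q|$.
Some $|v_x|$ is below $\epsilon$ with probability at most
$\epsilon V|Q|$. Therefore
\begin{equation}
\Prob\{g<\epsilon,\ |N-N_0|<J\}\le5JV|Q|\epsilon .
\label{weg}
\end{equation}
Taking $J=|Q|+1$ and using $\chi\le1/g$ gives
$\Prob\{\Phi_L>\lambda\}\le CL^{4d}/\lambda$. In particular
\begin{equation}
\Prob\{\Phi_L>\lambda\}\le CL^{3d}\lambda^{-1/7}\qquad(L\ge1).
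\label{apriori}
\end{equation}
So far $C$ grows with $K$, which would spoil (A). We now remove this
dependence. Define
\[
\Theta=\E\,\frac{1_{\{|v|\ge1/K\}}}{|v|},\qquad
q=K\,\E\min\{1,(Kv)^{-2}\},
\]
and suppose that $\Theta\le\theta<1$. We show that Eq.~(\ref{apriori})
then holds with $C$ depending only on $d$, $\theta$ and an upper bound
for $V$.

Fix $M\ge1$ and call $x$ \emph{resonant} if $|v_x|<M/K$. Put $w_x=0$ at
resonant sites and $w_x=1/|v_x|$ elsewhere, and let
$W_x=K^{-1}\sum_{|z-x|\le R}w_z$. For $x$ in a given block,
$K(W_x-\E w)$ is a signed sum of $2^d$ rectangular partial sums with a
common corner, inside a cube of side $3R$. For independent centered
variables, the mean square of the largest such partial sum is at most
$4^d$ times the total variance \cite{cairoli}. Thus
\begin{equation}
\Prob\{\max_{x\in i}|W_x-\E w|>\epsilon\}\le
\frac{C_d\,\E w^2}{\epsilon^2K}.
\label{conc}
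\end{equation}
Here $\E w\le\theta$ and $\E w^2\le VK/M$, and a block contains on
average at most $VM$ resonant sites. Put $\theta'=(1+\theta)/2$. Except
with probability $CL^d/M$, we then have $W_x\le\theta'$ throughout
$Q=Q_L$, and the number $r$ of resonant sites in $Q$ is at most $M^2$.

On this event $\sum_Qw_x\le CKL^d$. If $F,f\ge0$ on $Q$ satisfy
$F_x\le w_x(tF)_x+f_x$, then $\max tF\le\theta'\max tF+\|f\|_1/K$, and
so
\begin{equation}
\max tF\le C\|f\|_1/K,\qquad\|F\|_1\le CL^d\|f\|_1 .
\label{mini}
\end{equation}
We apply this three times, using Eq.~(\ref{one}). First take
$F_x=\chi^Q_{xy}$ with $y$ resonant, and $f=1/g$ on the resonant sites.
This gives $\sum_x\chi^Q_{xy}\le CL^dr/g$. Next take
$F_x=\sum_y\chi^Q_{xy}$, with $f$ equal to the last bound on resonant
sites and to $w$ elsewhere. This gives
\[
\Phi_L\le CL^{2d}\,[1+M^4/(Kg)] .
\]
Finally take $F_x=\bar G^Q_{xy}$, with $f=1$ at $y$ and on the resonant
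sites. This gives $T_y\le C(r+1)/K$, and hence
\[
|N-N_0|\le\sum_x\nu_x\le r+\sum_xw_xT_x<CL^dM^2 .
\]
We may therefore use Eq.~(\ref{weg}) with $J$ of order $L^dM^2$,
independent of $K$, and $\epsilon=1/(KM^3)$. The result is
$\Prob\{\Phi_L>CL^{2d}M^7\}\le CL^{2d}/M$ for every $M\ge1$. This is
Eq.~(\ref{apriori}) with the required constant.

The second step carries decay from one scale to all scales. Let $L_0$
be large, depending only on $d$ and the constant in
Eq.~(\ref{apriori}), and let $m\ge L_0^{-1/2}$. \emph{Suppose that, for
all $\Lambda$ and $i$,}
\begin{equation}
\Prob\{\phi_L(i)>e^{-m_LL}\}\le\exp(-L^{1/12})
\label{ind}
\end{equation}
\emph{holds with $m_L=2m$ for $L_0\le L\le L_0^2$. Then it holds for
all $L\ge L_0$, with $m_L\ge m$.}

For $L>L_0^2$ put $\ell=\lfloor\sqrt L\rfloor$ and
$m_L=m_\ell(1-\ell^{-1/2})$. Since
$L_0^{-1/2}+L_0^{-1}+L_0^{-2}+\cdots\le1/2$, we have $m_L\ge m$. Assume
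Eq.~(\ref{ind}) at scale $\ell$. Put $\zeta=e^{-m_\ell\ell}$ and
$p=\lceil\ell^{1/4}\rceil$, and call block $j$ bad if
$\phi_\ell(j)>\zeta$. Blocks more than $2\ell$ apart are bad
independently. The probability that $p$ bad blocks with $|j|\le L$ are
mutually so separated is at most $[(2L+1)^de^{-\ell^{1/12}}]^p$. The
probability that $\Phi_s(0)>1/\zeta$ for some $1\le s\le L$ is at most
$CL^{3d+1}e^{-\sqrt\ell/7}$. For large $L_0$ these add up to less than
$\exp(-L^{1/12})$. Suppose that neither event occurs.

Let shell $k$ consist of the blocks with $(k-1)l<|j|\le kl$, where
$l=\ell+1$. At most $5p$ shells contain a bad block with $|j|\le L$.
Take $F_x=(3^d/K)\sum_{u\in\partial Q}\chi^Q_{xu}$ with $Q=Q_L(0)$, and
$Y_k=\max_{|j|\le kl}F(j)$. Then $Y_0=\phi_L(0)$ and every
$Y_k\le1/\zeta$. Suppose that $4\le k\le L/l$ and that shells
$k-3,k-2,k-1$ contain no bad block. By Eq.~(\ref{block}),
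$F(j)\le\zeta Y_k$ on these shells. A second application gives
$F(j)\le\zeta^2Y_k$ on shell $k-2$. The second part of
Eq.~(\ref{block}), for the box $Q_{(k-3)l}(0)$, then gives
$F(j)\le\zeta Y_k$ on all the inner shells. Thus $Y_{k-1}\le\zeta Y_k$
for at least $L/l-4-15p$ values of $k$, while $Y_{k-1}\le Y_k$ always.
It follows that
\[
\phi_L(0)\le\zeta^{L/l-5-15p}\le e^{-m_\ell L(1-\ell^{-1/2})},
\]
which completes the induction.

Equation (\ref{ind}) implies localization. Put
$L=\lfloor\rho\rfloor-3$, which we may assume is at least $L_0$, and
let $x$ lie in block $i$. Equations (\ref{one}) and (\ref{block}), with
$\bar G\le1$, give
\[
\bar G^\Lambda_{xy}\le|v_x|^{-1}\sum_{|j-i|\le1}\phi_L(j).
\]
Since $|v_x|\ge e^{-mL/2}$ except with probability $Ve^{-mL/2}$,
Eq.~(\ref{loc}) follows. The right side does not depend on $\Lambda$
once $\Lambda$ contains the boxes. By the Borel--Cantelli lemma, almost
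surely every infinite-volume limit of ground states therefore obeys
$\langle a_x^\dagger a_y\rangle\le C_xe^{-c|x-y|/R}$.

The same bounds hold on a torus $\Lambda$ made of blocks, since the
boxes used do not wrap around it. Twist the hopping by phases
$\alpha_1,\alpha_2$ across two opposite seams. By gauge invariance the
energy depends only on $\alpha_1+\alpha_2$, so its curvature is
$\partial_1\partial_2E$. Up to sign, this is the time integral of the
connected correlation of the currents through the two seams. By
Eq.~(\ref{wick}), each term
$\langle(a_u^\dagger a_z)(\tau);a_{u'}^\dagger a_{z'}\rangle$ is at
most $G_{zu'}(\tau)G_{z'u}(-\tau)$ in modulus. Hence
$|\partial_1\partial_2E|\le|\Lambda|^2g^{-1}\max\bar G_{z'u}$, with
$z'$ and $u$ at opposite seams. By Eqs.~(\ref{loc}) and (\ref{weg}),
the stiffness is exponentially small in the side of the torus, with
probability tending to one.

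It remains to verify Eq.~(\ref{ind}) at the initial scales. Suppose
again that $\Theta\le\theta<1$, and take $M=1$. Then $\E w^2\le Kq$,
and a block contains on average at most $q$ resonant sites. Except with
probability $CL^dq$, the box $Q=Q_L(i)$ has no resonant site and
$W_x\le\theta'$ throughout. For $F_x=\sum_{u\in\partial Q}\chi^Q_{xu}$,
Eq.~(\ref{one}) then gives $\max tF\le\theta'/(1-\theta')$. The maximum
of $tF$ over $Q_k(i)$ is at most $\theta'$ times its maximum over
$Q_{k+1}(i)$, for $k\le L-2$. Hence $\phi_L\le C\theta'^{\,L}$. Define
$m$ by $e^{-4m}=\theta'$, choose $L_0$ large, and then require $q$ to
be small. We conclude that \emph{the system is localized if
$\Theta\le\theta<1$ and $q\le q_0$, where $q_0>0$ and the constants in
Eq.~(\ref{loc}) depend only on $d$, $\theta$ and a bound for $V$.}

For triangular $P$ and $\mu=\Delta$, integration gives
$\E(1/v)=\Delta_c/\Delta$. The density of $v$ has Lipschitz constant
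$\Delta^{-2}$. For $\mu=\Delta-\delta$ with $0\le\delta\le\Delta$ we
therefore have
\[
\Theta\le\frac{\Delta_c}{\Delta}+\frac{2\delta}{\Delta^2}\ln(2\Delta K),
\qquad q\le\frac{4\delta}{\Delta^2}+O\Big(\frac{\ln K}{K}\Big).
\]
For $\mu>\Delta$ the bounds hold with $\delta=0$. If
$\delta\le b/\ln K$, then $q\to0$ and $\Theta\le1-2(a-b)/\Delta^2+o(1)$.
If $\Delta\le\Delta_c$ and $\mu\ge\lambda_0+\epsilon$, then
$\Theta\le\E(\lambda_0+\epsilon+h)^{-1}<1$ and $q\le1/(K\epsilon^2)$.
This proves (A). For any $P$ with $V<1$ and any $\mu$, we have
$\Theta\le V[1+\ln(K/V)]$ and $q\le2V$. Since $V=2/\Delta$ for the
triangle, this proves the strong-disorder claims in (B).

For the band edge we use the Lifshitz tail argument \cite{kirsch}. Here
constants may depend on $t$ and $P$, and Eq.~(\ref{apriori}) holds
without any condition on $\Theta$. Take $\delta_0\le\Delta/2$. Every
$v_x$ is at least $\hat t-\delta_0$, and $v_x\ge\hat t+\Delta/2$ with
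probability at least $1/2$. Tile the lattice by cubes of side
$s=\lceil L_0^{1/(5d)}\rceil$. For $L\le L_0^2$, each tile meeting
$Q_L$ contains such a high site $z$, except with probability
$CL_0^{2d}2^{-s^d}\le\exp(-L_0^{1/6})$. Joining each site of the tile
to $z$ by a lattice path gives, for any real $f$,
\[
\sum_xf_x^2\le2ds^{d+1}\Big[f_z^2+\sum_{\langle xy\rangle}(f_x-f_y)^2\Big],
\]
with both sums over the tile. The quadratic form of $v-t$ is
$\frac12\sum t_{xy}(f_x-f_y)^2+\sum(v_x-\hat t)f_x^2$. For small enough
$\delta_0$ it follows that $v-t\ge\gamma=cL_0^{-2/5}$ on $Q_L$.

Let $B$ be a constant exceeding $\|v-t\|$. The series
$(v-t)^{-1}=\sum_k(B-v+t)^k/B^{k+1}$ has nonnegative entries, so
Eq.~(\ref{one}) gives $\chi^Q\le(v-t)^{-1}$ entry by entry. Only terms
with $k\ge L$ connect the central block to $\partial Q$. Hence
$\phi_L\le CL^d\gamma^{-1}(1-\gamma/B)^L$. For large $L_0$ this
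verifies the initial condition with $m=L_0^{-1/2}$, and completes (B).

To identify the localized phase as a glass, we turn the rare-region
argument of Ref.~\cite{fisher} into a variational one. Suppose that
$|\mu-\hat t|<\Delta$ and let $\epsilon$ be small. Choose a cube $X$
and a normalized $f$ on it with $(f,(\hat t-t)f)\le\epsilon$. Surround
$X$ by a much larger concentric cube $A$. With positive probability
$\hat t+\epsilon\le v_x\le\hat t+2\epsilon$ throughout $A$; call $A$
marked in that case. The ground state of $H_A$ is then empty, so
Eq.~(\ref{sl}) gives, in $\Lambda$,
\[
\langle n_x\rangle\le F_x=\sum_{u\in A,\,z\notin A}\chi^A_{xu}t_{uz}.
\]
Extend $F$ by one outside $A$. Equation (\ref{one}) gives
$F_x\le\frac{\hat t}{\hat t+\epsilon}\max_{|z-x|\le R}F_z$ on $A$. The
probability of finding any hole in $X$ can thus be made as small as we
wish by enlarging $A$.

Apply the unitary on $X$ that exchanges the empty state with the
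one-hole state $f$ and fixes their orthogonal complement. The resulting
changes in $H$ and $N$ are operators whose norms do not depend on $A$.
When $X$ is empty their expectations are $(f,(v-t)f)\le3\epsilon$ and
one. For large $A$, the energy therefore rises by at most $4\epsilon$,
and the mean hole number by at least $1/2$. Now tile $\Lambda$ by
copies of $A$ and do this in each of the $k$ marked tiles. The changes
add, since no term of $H$ touches two cores. Using the result as a
trial state at $\mu-9\epsilon$ gives
\[
E(\mu-9\epsilon)\le E(\mu)-9\epsilon N(\mu)-k\epsilon/2 .
\]
The left side is at least $E(\mu)-9\epsilon N(\mu-9\epsilon)$. Hence
$N(\mu-9\epsilon)-N(\mu)\ge k/18$, which is almost surely proportional
to the volume. So the density is strictly monotone and
$g\le9\epsilon$ eventually. Particle-hole symmetry gives the same for
$|\mu+\hat t|<\Delta$. These two intervals contain all the points in
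(C). Indeed they cover $|\mu|<\Delta+\hat t$ when $\Delta>1$, which
holds if $V<1$ or $\Delta>\Delta_c$. In the remaining cases
$\delta_0\le\Delta/2$, or $\lambda_0\ge1$ by Jensen's inequality.

To approach the boundary from higher densities we need a lower bound on
$\chi$. The commutator
$[a_x,H]=v_xa_x-(1-2n_x)\sum_zt_{xz}a_z$ gives, for $v_x>0$,
\begin{align*}
v_x\chi_{xy}={}&(1-2\nu_x)\delta_{xy}+(t\chi)_{xy}\\
&-2\sum_zt_{xz}\int\langle T_\tau(n_xa_z)(\tau)a_y^\dagger(0)\rangle\,d\tau .
\end{align*}
By Eq.~(\ref{wick}) the integral is at most
$\nu_x\chi_{zy}+\bar G_{xz}\chi_{xy}$. The case $v_x<0$ follows by
exchanging particles and holes. Summing over $y$,
\begin{equation}
(|v_x|+2T_x)\sum_y\chi_{xy}\ge(1-2\nu_x)(1+S_x).
\label{lower}
\end{equation}

In the setting of (D), let $x$ lie in block $0$ and take $M=K^\kappa$
with $0\le\kappa<1$. With $\delta=b/\ln K$, the range $|v|<\delta$
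contributes $2\delta\Delta^{-2}\ln(\delta K/M)$ to $\E w$, and the rest
tends to $\Delta_c/\Delta$. Thus
\[
\E w\to\Theta_\kappa=1-2[a-b(1-\kappa)]/\Delta^2 .
\]
Choose $\max(0,1-a/b)<\kappa<\kappa_1<\kappa_2<1$, so that
$\Theta_\kappa<1$, and fix $\theta''\in(\Theta_\kappa,1)$. Except with
probability $O(K^{-c})$, the box of radius $2\ln^2K$ blocks has
$W\le\theta''$ and at most $K^{\kappa_1}$ resonant sites. Inside it,
Eq.~(\ref{one}) gives
\[
(t\bar G)_{zy}\le\theta''\max_{|z'-z|\le R}(t\bar G)_{z'y}
+(K^{\kappa_1}+1)/K .
\]
Iterating $\lceil\ln^2K\rceil$ times, with $t\bar G\le1$, gives
$T_y\le CK^{\kappa_1-1}$ for all $y$ in any fixed box $Q_n(0)$. At
sites with $|v_y|\ge K^{\kappa_2-1}$, both $T_y/|v_y|$ and $\nu_y$ are
therefore $O(K^{\kappa_1-\kappa_2})$. It follows that
$\E\nu_x=O(K^{-c})$. The mean density is then $\Prob\{v<0\}+O(K^{-c})$,
as stated in (D).

Now use $M=K^{\kappa_2}$ in Eq.~(\ref{conc}). Together with
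Eq.~(\ref{lower}) it gives, with probability tending to one,
\[
S_z\ge(\Theta_{\kappa_2}-o(1))\Big(1+\min_{|z'-z|\le R}S_{z'}\Big)
\]
for $z\in Q_{n-1}(0)$. Hence
$S_x\ge\sum_{k=1}^n\Theta_{\kappa_2}^k-o(1)$. Here $n$ is arbitrary,
and $\Theta_{\kappa_2}$ can be taken as close as we wish to
$\min(1,\Theta_0)$. This proves the divergence in Eq.~(\ref{sus}) for
$b\ge a$, and the lower bound for $b<a$.

For the upper bound let $b<a$ and $\Theta_0<\theta_1<\theta<1$. Put
$F_z=K^{-1}\sum_y\chi^\Lambda_{zy}$, $Y_k=\max_{|i|\le2^k}F(i)$ and
$L_k=2^k-1$. Equation (\ref{sl}) gives
$F(i)\le\Phi_{L_k}(i)+\phi_{L_k}(i)Y_{k+1}$ for $|i|\le2^k$. By
Eqs.~(\ref{apriori}) and (\ref{ind}),
\[
Y_k\le e^{mL_k/4}+e^{-mL_k}Y_{k+1}\qquad\text{for all }k\ge k_0,
\]
except with a probability that vanishes as $k_0\to\infty$, uniformly in
$K$ and $\Lambda$. The $Y_k$ are bounded because $\Lambda$ is finite.
Iteration therefore gives $Y_{k_0}\le Ce^{mL/4}$, with $L=L_{k_0}$. As
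$K\to\infty$ with $M=1$, the box $Q_L(0)$ is free of resonant sites and
has $W\le\theta_1$, with probability tending to one. In $Q_{L-1}(0)$ we
then have $S_z\le\theta_1(1+\max_{|z'-z|\le R}S_{z'})$, so
\[
S_x\le\theta_1/(1-\theta_1)+C\theta_1^Le^{mL/4}.
\]
Since $\theta_1\le e^{-4m}$, the last term vanishes as $k_0\to\infty$.
Letting $\theta_1\to\Theta_0$ completes (D).

Finally, the hard core is not essential for localization. Let the $a_x$
be ordinary bosons and add $\frac U2\sum_xn_x(n_x-1)$, with $U>0$, to
Eq.~(\ref{ham}). \emph{For fixed $R$, $U$, $P$ and any bounded range of
$\mu$, this Bose--Hubbard model obeys Eq.~(\ref{loc}) when $\hat t$ is
small enough.} In the spirit of the Griffiths--Simon construction
\cite{gs}, replace each site by $s$ hard-core sites of energy
$v_x+U(s-1)/2$. Let the hopping be $U/2$ within a cluster and
$t_{xy}/s$ between clusters. The ground state is symmetric in each
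cluster, by the Perron--Frobenius theorem. On such states a cluster
with $n$ particles has energy $v_xn+Un(n-1)/2$, and $s^{-1/2}$ times
the sum of its annihilators has matrix element
$\sqrt{n}\sqrt{1-(n-1)/s}$. Sectors with large $N$ lie above the vacuum
uniformly in $s$, and the remaining finite matrices converge. Summing
Eq.~(\ref{sl}) over clusters and letting $s\to\infty$ thus proves it
for the Bose--Hubbard model.

At the site of largest $\langle n_x\rangle$, the ground-state condition
$\langle a_x^\dagger[H,a_x]\rangle\ge0$ gives
$\langle n_x\rangle\le1+(\hat t+|v_x|)/U$. Hence $\bar G\le C$,
$\chi\le C/g$ and $N\le C|Q|$. The proof of Eq.~(\ref{weg}), with
$N_0=0$, then gives Eq.~(\ref{apriori}). In Eq.~(\ref{one}), $1/|v_x|$
is replaced by the one-site susceptibility, which is at most
$C/\min_{n\ge0}|v_x+Un|$. As $\hat t\to0$, with probability tending to
one this is below $\hat t^{-1/2}$ throughout any fixed box, and then
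$\phi_L\le C\hat t^{(L-1)/2}$. The initial condition holds with $m=1$,
and Eq.~(\ref{loc}) follows. The energy per site is concave in $\mu$
and within $O(\hat t)$ of its atomic value, so the density tends to its
atomic value. The result thus covers noninteger fillings.

In summary, hard-core bosons with finite-range hopping have a gapless,
non-superfluid ground state over an open range of densities, in every
dimension. This phase borders the Mott insulator for any disorder,
including the uniform distribution, for which the infinite-range model
has no localized ground state. For the triangular distribution the
localized line of PZS opens into a region that penetrates the band to a
depth $(a-o(1))/\ln K$. The glass then holds of order $K/\ln^2K$ holes
within one hopping range, where the blocking argument of PZS counted
one. The constant $a$ is exact in the sense of Eq.~(\ref{sus}): the
susceptibility has a finite limit on one side and diverges on the
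other. We have not proved long-range order beyond this boundary at
fixed $K$. We expect it for $d\ge2$, whereas in $d=1$ the boundary
should become a crossover to a longer localization length.

\end{document}
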